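\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\w}{\mathsf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
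\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Comparison theorems outside convex obstacles]{Sharp comparison theorems and a transport inequality for isoperimetry outside convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two sharp comparison theorems for the isoperimetric problem outside a bounded convex obstacle, in every dimension and for every volume, and we characterize their equality cases. First, among convex obstacles whose projections have area at most a given number, the flat disk has the lowest isoperimetric profile. This strengthens the Choe--Ghomi--Ritor\'e inequality and answers a question of Maggi and Novack. Second, among convex obstacles with a given positive lower bound on the Gauss curvature, the ball has the lowest profile, for every contact angle. The argument also solves the isoperimetric problem outside oblate spheroids. Both theorems come from a transport inequality, based on composing two gradients of convex functions. This inequality also shows that centrally symmetric sets outside a centrally symmetric convex obstacle satisfy the Euclidean isoperimetric inequality with no loss in the constant.
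\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $W\subset\R^{n+1}$, $n\ge1$, be a closed convex set, and let $\Om=\R^{n+1}\setminus W$. We study the {\bf exterior isoperimetric profile}
\[
\psi_W(v)=\inf\big\{P(E;\Om):E\subset\Om\,,\ |E|=v\big\}\,,\qquad v>0\,,
\]
where $|E|$ is the volume of $E$ and $P(E;\Om)$ is its perimeter in $\Om$. Thus the part of $\pa E$ that wets the obstacle $W$ has no cost.

Two general results describe $\psi_W$. Let $B^{(v)}$ be a ball of volume $v$ and $J$ a half-space. Choe, Ghomi and Ritor\'e \cite{CGR} proved that
\begin{equation}\label{cgr}
\psi_W(v)\ge\psi_J(v)=2^{-1/(n+1)}\,P(B^{(v)})\,,\qquad\forall v>0\,.
\end{equation}
For compact $W$, convex or not, Maggi and Novack \cite{MN} proved that
\begin{equation}\label{mn}
\lim_{v\to\infty}\big(\psi_W(v)-P(B^{(v)})\big)=-\Rr(W)\,,\qquad \Ss(W)\le\Rr(W)\le\P(W)\,.
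\end{equation}
Here $\Rr(W)$ is their isoperimetric residue, $\Ss(W)$ is the largest area of a hyperplane section of $W$, and $\P(W)$ is the largest area of an orthogonal projection of $W$ on a hyperplane. So, for a bounded obstacle and a large volume, \eqref{cgr} is off by the factor $2^{1/(n+1)}$, while \eqref{mn} says nothing about any given volume. In \cite[Remark 1.8]{MN} it is asked whether convex obstacles satisfy global bounds stronger than \eqref{cgr}.

The comparison with half-spaces has been developed in several directions. Its equality cases and rigidity are studied in \cite{FM,FMMN}, and versions in higher codimension are in \cite{Kru,LWW}. Fusco, Julin, Morini and Pratelli \cite{FJMP} extended it to capillary energies with any contact angle, using the Alexandrov--Bakelman--Pucci method. Anisotropic capillary energies are considered in \cite{CQZ,Anis}. A half-space has no length scale, however, and so a comparison with it cannot detect the size or the curvature of $W$.

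We answer the question of \cite{MN} with two comparison theorems whose model obstacles are bounded. If $D_\rho$ is a closed flat $n$-dimensional disk of radius $\rho$, and $B_R$ is the open ball of radius $R$ centered at the origin, then
\begin{align}
\P(W)\le\H^n(D_\rho)\qquad&\Longrightarrow\qquad\psi_W\ge\psi_{D_\rho}\ \mbox{ on $(0,\infty)$}\,,\label{over 1}
\\
\mbox{Gauss curvature of $\pa W$}\ \ge R^{-n}\qquad&\Longrightarrow\qquad\psi_W\ge\psi_{\ov B_R}\ \mbox{ on $(0,\infty)$}\,.\label{over 2}
\end{align}
The first bound equals \eqref{cgr} for small volumes and turns into $\Rr(W)\le\P(W)$ as $v\to\infty$. The second is a statement of L\'evy--Gromov type for exterior domains, and it holds for every contact angle.

Both follow from a {\bf transport inequality}. We map an arbitrary competitor $E$ onto a ball with a {\it convex hole}, in such a way that the flux of the map through the wetted region is controlled by the support function of the hole. Lower bounds on $\psi_W$ are thereby reduced to extremal problems for convex subsets of a ball, which can be solved exactly.

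We fix some terminology. A {\bf convex body} is a compact convex set with non-empty interior. For a non-empty compact convex set $K$, we denote by $h_K(y)=\max_{x\in K}x\cdot y$ its support function and by $S_K$ its surface area measure. When $K$ is a convex body, $S_K$ is the image on $\SS^n$ of the area measure of $\pa K$ under the outer normal. A set $E\subset\Om$ is {\bf admissible} if $0<|E|<\infty$ and $P(E;\Om)<\infty$. Its reduced boundary and outer normal are $\pa^*E$ and $\nu_E$, as in \cite{Mag}, and admissible sets are identified when they differ by a null set. We set $\om_n=\H^n(D_1)$, $e=e_{n+1}$, and $t_\pm=\max\{\pm t,0\}$.

\subsection{Comparison with flat disks}
Given $\rho>0$, we define the {\bf disk drop} $C_\rho(v)$ of volume $v$ as the set
\begin{equation}\label{disk drop}
C_\rho(v)=\big\{x\in B_r:x\cdot e>-t\,r\big\}\,,
\end{equation}
where $r>0$ and $t\in[0,1)$ are determined by $|C_\rho(v)|=v$ and by the following rule. If $v\le|B_\rho|/2$, then $t=0$, so that $C_\rho(v)$ is a half-ball. If $v>|B_\rho|/2$, then $r\sqrt{1-t^2}=\rho$, so that the flat base of $C_\rho(v)$ has radius $\rho$. We denote by $\Psi_\rho(v)$ the area of the spherical part of $\pa C_\rho(v)$.

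\begin{theorem}[Comparison with flat disks]\label{thm disk}
Let $W\subset\R^{n+1}$ be a non-empty compact convex set with $\P(W)\le\om_n\,\rho^n$, where $\rho>0$. Then:

\noindent{\bf (i):} $\psi_W(v)\ge\psi_{D_\rho}(v)=\Psi_\rho(v)$ for every $v>0$;

\noindent{\bf (ii):} an admissible set $E$ satisfies $P(E;\Om)=\Psi_\rho(|E|)$ if and only if it is congruent to $C_\rho(|E|)$ and its flat base is contained in $\pa W$;

\noindent{\bf (iii):} if $\psi_W(v)=\psi_{D_\rho}(v)$ for one value $v\ge|B_\rho|/2$, then $\pa W$ contains a flat disk of radius $\rho$; and if $\pa W$ contains such a disk, then $\psi_W=\psi_{D_\rho}$ on $(0,\infty)$.
\end{theorem}

\begin{remark}[Relation to \eqref{cgr} and \eqref{mn}]
We have $\Psi_\rho(v)=\psi_J(v)$ if $v\le|B_\rho|/2$, and $\Psi_\rho(v)>\psi_J(v)$ otherwise. The Euclidean isoperimetric inequality applied to $C_\rho(v)$ gives $\Psi_\rho(v)\ge P(B^{(v)})-\om_n\rho^n$. Hence, for convex obstacles, the limit bound in \eqref{mn} holds at every volume:
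\[
P(B^{(v)})-\P(W)\le\psi_W(v)\le P(B^{(v)})\,,\qquad\forall v>0\,.
\]
If $\Ss(W)=\P(W)=\om_n\rho^n$, as happens for every ellipsoid, then \eqref{mn} shows that $\psi_W(v)-\Psi_\rho(v)\to0$ as $v\to\infty$. Convexity cannot be dropped, as the example $W=\pa B_1$, $E=B_1$ shows.
\end{remark}

\begin{remark}[Diameter and surface area]
The isodiametric inequality gives $\P(W)\le\om_n(\diam W/2)^n$, and Cauchy's projection formula gives $\P(W)\le S_W(\SS^n)/2$. So the flat disk also has the lowest profile among convex obstacles with given diameter, and among those with given surface area, if both sides of the disk are counted.
\end{remark}

\subsection{Comparison under curvature bounds}
Now let $W$ be a convex body. Given a contact angle $\vt\in(0,\pi)$, set $\s=-\cos\vt$ and consider the capillary energy and its profile,
\[
\E_{W,\s}(E)=P(E;\Om)+\s\,P(E;\pa W)\,,\qquad \psi_{W,\s}(v)=\inf\big\{\E_{W,\s}(E):|E|=v\big\}\,.
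\]
The infimum is over admissible sets, so that $\psi_{W,0}=\psi_W$.

Our models are the {\bf oblate bodies}. These are the convex bodies $Z$ with $C^2$ boundary that are rotationally symmetric about the axis $\R\,e$ and symmetric about $e^\perp$, and whose Gauss curvature is positive and non-decreasing from the poles to the equator. Balls and oblate spheroids are examples.

For $\a\in[0,\pi]$ we set $A_\a=\{\theta\in\SS^n:\theta\cdot e>\cos\a\}$. For a Borel set $A\subset\SS^n$, we let $A^*$ be the cap $A_\a$ with the same area as $A$. An open set $A\subset\SS^n$ is called {\bf convex} if it is the trace on $\SS^n$ of an open convex cone not containing the origin.

Let $Z$ be oblate and $\a\in(0,\pi-\vt)$. Let $\Gamma_\a$ be the parallel of $\pa Z$ along which the outer normal makes the angle $\a$ with $e$. Let $B$ be the open ball with $\Gamma_\a\subset\pa B$ whose outer normal along $\Gamma_\a$ makes the angle $\a+\vt$ with $e$. The {\bf polar drop} $E_\a$ is the part of $B\setminus Z$ that lies above the hyperplane of $\Gamma_\a$. It is bounded by a spherical cap and by the {\bf wetted cap} $\{x\in\pa Z:\nu_Z(x)\in A_\a\}$. The volumes of the polar drops cover $(0,\infty)$; see Lemma \ref{lemma lens}.

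\begin{theorem}[Comparison under curvature bounds]\label{thm curvature}
Let $W\subset\R^{n+1}$ be a convex body and let $Z$ be an oblate body. Assume one of the following:

\noindent{\bf (a):} $\s\in(-1,1)$, $Z=\ov B_R$, and $S_W\le R^n\,\H^n$ as measures on $\SS^n$;

\noindent{\bf (b):} $\s\in[0,1)$, and $S_W(A)\le S_Z(A^*)$ for every open convex set $A\subset\SS^n$.

\noindent Then, for every $v>0$ and every polar drop $E_\a$ of $Z$ with $|E_\a|=v$,
\begin{equation}\label{curvature comparison}
\psi_{W,\s}(v)\ge\psi_{Z,\s}(v)=\E_{Z,\s}(E_\a)\,.
\end{equation}
Moreover, an admissible set $E\subset\Om$ with $|E|=v$ satisfies $\E_{W,\s}(E)=\psi_{Z,\s}(v)$ if and only if it is congruent to $E_\a$ and its wetted cap is contained in $\pa W$.
\end{theorem}

\begin{remark}[On assumption (a)]
When $\pa W$ is of class $C^2$, the condition on $S_W$ holds if the Gauss curvature is at least $R^{-n}$. No lower bound on the individual principal curvatures is needed. For $n\ge2$ the Gauss curvature cannot be replaced by the mean curvature. Indeed, a long and thin prolate spheroid can have both its mean curvature and $\Ss(W)$ as large as we wish, and then $\psi_W(v)<\psi_{\ov B_R}(v)$ for large $v$, by \eqref{mn}.
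\end{remark}

\begin{remark}[On assumption (b)]
Assumption (b) is a rearrangement condition, and it allows $W$ to be flatter than $Z$ in some directions. It always holds for $W=Z$. In particular, {\it the isoperimetric sets outside an oblate spheroid are bounded by spherical caps, for every volume and in every dimension}.
\end{remark}

\subsection{The transport inequality}
We first state a consequence of the transport inequality that explains the loss of a factor in \eqref{cgr}. The {\bf vector area} of an admissible set $E$ is
\[
\va(E)=\int_{\Om\cap\pa^*E}\nu_E\,d\H^n\,.
\]

\begin{theorem}[Vector area inequality]\label{thm vector}
Let $W\subset\R^{n+1}$ be a non-empty closed convex set, possibly unbounded, and let $E$ be admissible. Then, for every convex body $L$,
\begin{equation}\label{vector}
\int_{\Om\cap\pa^*E}h_L(\nu_E)\,d\H^n+h_L\big(-\va(E)\big)\ge(n+1)\,|L|^{1/(n+1)}\,|E|^{n/(n+1)}\,.
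\end{equation}
In particular, $P(E;\Om)+|\va(E)|\ge P(B^{(|E|)})$.
\end{theorem}

In other words, the Wulff inequality remains true when the whole wetted region is replaced by a single flat face with the same vector area. Choosing $L=\ov B_1\cap\{x:x\cdot\va(E)\ge0\}$ gives back \eqref{cgr}.

\begin{remark}[Symmetric sets]
If $W=-W$ and $E=-E$, then $\va(E)=0$, and therefore
\[
P(E;\Om)\ge P(B^{(|E|)})\,.
\]
Equality holds for two equal half-balls resting on opposite faces of a cube. By the rearrangement argument of \cite{Tal}, even functions on $\Om$ then satisfy the Sobolev inequalities with the sharp constants of $\R^{n+1}$, with no boundary condition on $\pa W$.
\end{remark}

\begin{theorem}[Transport inequality]\label{thm transport}
Let $W\subset\R^{n+1}$ be a non-empty compact convex set and let $E$ be admissible. There is a Radon measure $\w$ on $\SS^n$ with the following properties.

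\noindent{\bf (i):} $0\le\w\le S_W$ and $\int_{\SS^n}\theta\,d\w(\theta)=\va(E)$. If $W$ is a convex body, then $\w(\SS^n)=P(E;\pa W)$.

\noindent{\bf (ii):} For every convex body $L$ with $|L|\ge|E|$ there is a non-empty compact convex set $Q\subset L$ such that $|L\setminus Q|=|E|$ and
\begin{equation}\label{transport}
\int_{\Om\cap\pa^*E}h_L(\nu_E)\,d\H^n\ge(n+1)\,|E|+\int_{\SS^n}h_Q\,d\w\,.
\end{equation}

\noindent{\bf (iii):} The set $Q$ in (ii) can be chosen so that the following holds. If $L=\ov B_r$, $|Q|>0$, $B_r\setminus Q$ is connected, and \eqref{transport} is an equality, then for some $z\in\R^{n+1}$
\[
E=z+(B_r\setminus Q)\,,\qquad z+(B_r\cap\pa Q)\subset\pa W\,.
\]
\end{theorem}

The measure $\w$ records the normals of $W$ along the wetted region.

\begin{remark}[Comparison with other transport arguments]
We follow Gromov's proof of the isoperimetric inequality \cite{MS}, in its version based on Brenier's map; see \cite{FMP}. The difficulty outside an obstacle is that the Brenier map of $E$ comes with no useful bound on its normal component along the wetted region. We use instead a map $T=\nabla\vphi\circ\nabla g$, where $\vphi$ and $g$ are convex and $W=\{g=0\}$. The first factor $\nabla g$ collapses $W$ to the origin, and the monotonicity of $\nabla\vphi$ {\it at the origin} gives the missing bound, with $Q=\pa\vphi(0)$. Although $T$ need not be a gradient, $\nabla T$ is a product of two non-negative symmetric matrices and so has non-negative real eigenvalues. This last observation is familiar from transport with non-quadratic costs \cite[Section 6.2]{AGS}.
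\end{remark}

\begin{remark}[The half-space inequality of \cite{FJMP}]
For a convex body $W$, that inequality is immediate from Theorem \ref{thm transport}. Choose $r$ so that $B_r\cap\{x\cdot e>r\cos\vt\}$ has volume $|E|$, and take $L=\ov B_r$. The volume of $Q$ forces $h_Q\ge r\cos\vt$ on $\SS^n$. Hence \eqref{transport} gives $\E_{W,\s}(E)\ge(n+1)|E|/r$, which is the energy of the spherical drop on a half-space.
\end{remark}

\subsection{Organization of the paper}
In section \ref{section transport} we prove Theorem \ref{thm transport}. In section \ref{section disk} we deduce Theorem \ref{thm vector} and Theorem \ref{thm disk}; there we only use one point of the hole $Q$. For Theorem \ref{thm curvature} the shape of $Q$ matters, and in section \ref{section extremal} we identify the least favorable shape. The proof of Theorem \ref{thm curvature} is completed in section \ref{section curvature}. From now on we write $N=n+1$.

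\section{A transport inequality outside convex sets}\label{section transport}

\subsection{Background}
We use two results on optimal transport. The first is the theorem of Brenier \cite{Bre} and McCann \cite{McC95}. If $\mu_1$ and $\mu_2$ are finite Borel measures on $\R^N$ with the same mass, and $\mu_1$ is absolutely continuous, then $(\nabla u)_\#\mu_1=\mu_2$ for some convex function $u:\R^N\to(-\infty,\infty]$. The second is the Monge--Amp\`ere equation \cite[Theorem 4.4, Remark 4.5]{McC97}. If $u$ is convex and $(\nabla u)_\#(f_1\,dx)=f_2\,dx$, with $f_1,f_2\ge0$ integrable, then
\begin{equation}\label{MA}
f_1=f_2(\nabla u)\,\det\nabla^2u\qquad\mbox{a.e. on $\{f_1>0\}$}\,.
\end{equation}
Here $\nabla^2u$ is the Alexandrov Hessian, that is, the density of the absolutely continuous part of the distributional Hessian.

We also use three facts from \cite[Chapters 4, 5, 7]{Sch}. The map $K\mapsto S_K$ is weakly continuous under Hausdorff convergence of compact convex sets. Cauchy's formula states that the projection of $K$ on $\nu^\perp$, $\nu\in\SS^n$, has area $\int_{\SS^n}(\theta\cdot\nu)_+\,dS_K(\theta)$. Finally, Minkowski's inequality states that, for convex bodies $K$ and $K'$,
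\begin{equation}\label{minkowski}
\int_{\SS^n}h_{K'}\,dS_K\ge N\,|K|^{n/N}\,|K'|^{1/N}\,,
\end{equation}
with equality if and only if $K$ and $K'$ are homothetic.

\subsection{Proof of the transport inequality}

\begin{proof}[Proof of Theorem \ref{thm transport}]
We set $\Sigma=\Om\cap\pa^*E$. Integrals over $\Sigma$ are with respect to $\H^n$.

\noindent{\bf Step one:} We construct a map that collapses $W$ to a point. Let
\[
g(x)=\int_{\SS^n}\big(x\cdot\theta-h_W(\theta)\big)_+^4\,d\H^n_\theta\,,\qquad G=\nabla g\,.
\]
The function $g$ is non-negative, convex, coercive and of class $C^3$, and it vanishes on $W$. If $x\in\Om$, then $\{\theta:x\cdot\theta>h_W(\theta)\}$ is open and non-empty. Hence $g(x)>0$ and $\nabla^2g(x)$ is positive definite. It follows that $G$ vanishes exactly on $W$, and that
\[
\big(G(x)-G(y)\big)\cdot(x-y)>0\qquad\mbox{whenever $x\in\Om$ and $y\ne x$}\,.
\]
Thus $G$ is a $C^2$ diffeomorphism of $\Om$ onto an open subset of $\R^N\setminus\{0\}$. For $t>0$, the set $W_t=\{g\le t\}$ is a convex body with outer normal $G/|G|$, and $W_t\to W$ in Hausdorff distance as $t\to0^+$.

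\noindent{\bf Step two:} We construct $\w$ and prove (i). The Lipschitz functions
\[
\chi_\e=\min\big\{(g/\e-1)_+\,,\,1\big\}
\]
vanish near $W$ and increase to $1_\Om$ as $\e\to0^+$. Their gradients are $\nabla\chi_\e=\e^{-1}\,G\,1_{\{\e<g<2\e\}}$. Define measures $\w_\e$ on $\SS^n$ by
\[
\int_{\SS^n}f\,d\w_\e=\int_Ef\Big(\frac G{|G|}\Big)\,|\nabla\chi_\e|\,,\qquad f\in C^0(\SS^n)\,.
\]
Define $\w_\e'$ in the same way, with $\Om\setminus E$ in place of $E$. By the coarea formula,
\begin{equation}\label{sum of w}
\w_\e+\w_\e'=\frac1\e\int_\e^{2\e}S_{W_t}\,dt\ \rightharpoonup\ S_W\qquad\mbox{as $\e\to0^+$}\,.
\end{equation}
We fix a sequence $\e_k\to0^+$ such that $\w_{\e_k}\rightharpoonup\w$. Then $0\le\w\le S_W$. By the divergence theorem,
\[
\int_{\SS^n}\theta\,d\w_\e=\int_E\nabla\chi_\e=\int_\Sigma\chi_\e\,\nu_E\ \to\ \va(E)\,.
\]
Here and below, the divergence theorem is first applied with a cut-off between $B_s$ and $B_{2s}$. For bounded vector fields the resulting error is ${\rm O}(|E|/s)$, and it disappears as $s\to\infty$.

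Now assume that $W$ is a convex body. The measures $D(\chi_\e1_E)=\chi_\e\,D1_E+1_E\nabla\chi_\e\,dx$ have bounded mass. So $E$ has finite perimeter in $\R^N$, and $1_E\nabla\chi_\e\,dx$ converges weakly to the restriction of $D1_E$ to $\pa W$. By lower semicontinuity of the mass, $P(E;\pa W)\le\w(\SS^n)$. The same argument and \eqref{sum of w} give $P(\Om\setminus E;\pa W)\le S_W(\SS^n)-\w(\SS^n)$. On the other hand,
\[
P(E;\pa W)+P(\Om\setminus E;\pa W)\ge P(\Om;\pa W)=S_W(\SS^n)\,.
\]
Both inequalities are therefore equalities, and (i) is proved.

\noindent{\bf Step three:} We construct $Q$ and the transport map. By step one, the measure $\mu=G_\#(1_E\,dx)$ is absolutely continuous. Its density at $G(x)$, for $x\in E$, is $1/\det\nabla^2g(x)$. By the Brenier--McCann theorem there is a convex function $u$, finite in the interior of $L$, such that
\begin{equation}\label{brenier}
(\nabla u)_\#(1_L\,dx)=\mu+\big(|L|-|E|\big)\,\de_0\,.
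\end{equation}
We set
\[
\vphi(y)=\sup_{\xi\in{\rm int}\,L}\big\{\xi\cdot y-u(\xi)\big\}\,,\qquad Q=\pa\vphi(0)\,.
\]
The function $\vphi$ is convex and Lipschitz on $\R^N$, and all its subdifferentials are contained in $L$. In particular, $Q$ is a non-empty compact convex subset of $L$. If $u$ is differentiable at $\xi\in{\rm int}\,L$, then by convex duality
\begin{equation}\label{duality}
\xi\in\pa\vphi(y)\qquad\mbox{if and only if}\qquad y=\nabla u(\xi)\,.
\end{equation}
Hence $Q$ is equivalent to $L\cap\{\nabla u=0\}$, and \eqref{brenier} gives $|Q|=|L|-|E|$. Since $\vphi$ is differentiable $\mu$-a.e., \eqref{brenier} and \eqref{duality} also give $\nabla\vphi(\nabla u(\xi))=\xi$ for a.e. $\xi\in L\setminus Q$. Therefore $(\nabla\vphi)_\#\mu=1_{L\setminus Q}\,dx$.

We now define, a.e. in $\Om$,
\[
T=\nabla\vphi\circ G\,,\qquad M=\nabla^2\vphi(G)\,\nabla^2g\,.
\]
Then $T\in L\setminus Q$ a.e. on $E$, and \eqref{MA} gives $\det M=1$ a.e. on $E$. The matrix $M$ is similar to $(\nabla^2g)^{1/2}\,\nabla^2\vphi(G)\,(\nabla^2g)^{1/2}$, which is symmetric and non-negative. By the arithmetic-geometric mean inequality, a.e. on $E$ we have
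\begin{equation}\label{amgm}
\tr M\ge N\,,\qquad\mbox{with equality only if $M=\Id$}\,.
\end{equation}
The monotonicity of $\pa\vphi$ gives $(\nabla\vphi(y)-p)\cdot y\ge0$ for every $p\in Q$. We take $y=G(x)$ and recall that $\nabla\chi_\e$ is a non-negative multiple of $G$. This yields the key bound
\begin{equation}\label{key}
T\cdot\nabla\chi_\e\ge h_Q(\nabla\chi_\e)\qquad\mbox{a.e. in $\Om$}\,.
\end{equation}

\noindent{\bf Step four:} We prove \eqref{transport}. Let $\vphi_\de$ be a standard mollification of $\vphi$, and let $T_\de=\nabla\vphi_\de\circ G$. This is a $C^1$ vector field with values in $L$, and
\[
\Div T_\de=\tr\big(\nabla^2\vphi_\de(G)\,\nabla^2g\big)\ge0\,.
\]
As $\de\to0^+$ we have $T_\de\to T$ and $\nabla T_\de\to M$ a.e. in $\Om$. By \eqref{amgm} and dominated convergence, $(\Div T_\de-N)_-\to0$ in $L^1(E)$. Consider
\[
\mathcal D(\e,\de)=\int_\Sigma\chi_\e\,\big(h_L(\nu_E)-T_\de\cdot\nu_E\big)+\int_E\chi_\e\,\big|\Div T_\de-N\big|\,.
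\]
Both integrands are non-negative, so $\mathcal D(\e,\de)$ is non-negative and non-increasing in $\e$. The divergence theorem applied to $\chi_\e T_\de$ gives
\[
\mathcal D(\e,\de)=\int_\Sigma\chi_\e\,h_L(\nu_E)-N\int_E\chi_\e-\int_ET_\de\cdot\nabla\chi_\e+2\int_E\chi_\e\,(\Div T_\de-N)_-\,.
\]
Fix $\e>0$ and use this identity with $\e_k<\e$ in place of $\e$. By \eqref{key},
\[
\limsup_{\de\to0^+}\mathcal D(\e,\de)\le\int_\Sigma\chi_{\e_k}\,h_L(\nu_E)-N\int_E\chi_{\e_k}-\int_{\SS^n}h_Q\,d\w_{\e_k}\,.
\]
Letting $k\to\infty$ we find, for every $\e>0$,
\begin{equation}\label{deficit}
0\le\limsup_{\de\to0^+}\mathcal D(\e,\de)\le\int_\Sigma h_L(\nu_E)-N\,|E|-\int_{\SS^n}h_Q\,d\w\,.
\end{equation}
This proves (ii).

\noindent{\bf Step five:} We prove (iii). Let $K\subset\Om$ be compact. Since $h_L=r$ on $\SS^n$, equality in \eqref{transport} and \eqref{deficit} imply
\begin{equation}\label{two limits}
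\int_{\Sigma\cap K}(r-T_\de\cdot\nu_E)\to0\,,\qquad\int_{E\cap K}|\Div T_\de-N|\to0\,.
\end{equation}
The second limit and \eqref{amgm} give $M=\Id$ a.e. on $E$. As $\nabla^2g$ is uniformly positive definite on $K$, we have $|\nabla T_\de|\le C(K)\,\Div T_\de$ on $K$. The right-hand side converges in $L^1(E\cap K)$, and so
\begin{equation}\label{gradient limit}
\nabla T_\de\to\Id\qquad\mbox{in $L^1(E\cap K)$}\,.
\end{equation}

We now show that $E$ is open. The functions $f_\de=(r^2-|T_\de|^2)\,1_E$ converge in $L^1$ to $f=(r^2-|T|^2)\,1_E$. In $\Om$ they satisfy
\[
Df_\de=-2\,(\nabla T_\de)^{\rm T}\,T_\de\,1_E\,dx+(r^2-|T_\de|^2)\,D1_E\,.
\]
On $\Sigma$ we have $0\le r^2-|T_\de|^2\le2r\,(r-T_\de\cdot\nu_E)$. Thus \eqref{two limits} and \eqref{gradient limit} give $Df=-2\,T\,1_E\,dx$ in $\Om$, and we can take $f$ to be locally Lipschitz in $\Om$. Since $|T|<r$ a.e. on $E$, the set $E$ is equivalent to the open set $\{f>0\}\subset\Om$.

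Let $E_1$ be a connected component of $\{f>0\}$. By \eqref{gradient limit} there is $z$ such that $T(x)=x-z$ a.e. on $E_1$. Hence $f(x)=r^2-|x-z|^2$ on $E_1$, and the open set $U=E_1-z$ is contained in $B_r$. Moreover $|U\cap Q|=0$. Since $Q$ is the closure of its interior, it follows that $U\subset B_r\setminus Q$.

Let $x\in\pa E_1$. If $x\in\Om$, then $f(x)=0$, and so $x-z\in\pa B_r$. If $x\in W$, we choose $x_j\to x$ with $x_j\in E_1$ and $\nabla\vphi(G(x_j))=x_j-z$. Since $G(x_j)\to0$ and the graph of $\pa\vphi$ is closed, we get $x-z\in Q$. Thus $U$ is open and relatively closed in the connected set $B_r\setminus Q$. We conclude that $U=B_r\setminus Q$, and $E=E_1$ because the volumes agree. Finally, every point of $z+(B_r\cap\pa Q)$ belongs to $\pa E_1$ and not to $z+\pa B_r$. It therefore lies in $W\cap\pa E_1\subset\pa W$.
\end{proof}

\section{Vector areas and flat disks}\label{section disk}

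By Theorem \ref{thm transport}-(i), every point $p\in Q$ satisfies
\begin{equation}\label{one point}
\int_{\SS^n}h_Q\,d\w\ge\int_{\SS^n}p\cdot\theta\,d\w(\theta)=p\cdot\va(E)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm vector}]
First let $W$ be compact. Both sides of \eqref{vector} are homogeneous of degree one in $L$, so we can assume $|L|=|E|$. The set $Q$ is non-empty, and any $p\in Q\subset L$ satisfies $p\cdot\va(E)\ge-h_L(-\va(E))$. Thus \eqref{vector} follows from \eqref{transport} and \eqref{one point}.

If $W$ is unbounded, we apply this to the obstacle $W\cap\ov B_s$ and the set $E\cap B_s$. For a.e. large $s$, the reduced boundary of $E\cap B_s$ outside this obstacle consists of $\Om\cap B_s\cap\pa^*E$ and of a subset of $\pa B_s$ of area $\H^n(E\cap\pa B_s)$. As $|E|<\infty$, this area tends to zero along a sequence of such radii $s\to\infty$, and \eqref{vector} passes to the limit.
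\end{proof}

\begin{proof}[Proof of Theorem \ref{thm disk}]
{\bf Step one:} We prove (i). Let $E$ be admissible, let $v=|E|$, and let $r$ and $t$ be as in \eqref{disk drop}. The divergence theorem on $C_\rho(v)$ gives
\begin{equation}\label{disk identity}
N\,v=r\,\Psi_\rho(v)+t\,r\,\om_n\rho^n\,.
\end{equation}
For $\nu\in\SS^n$, Theorem \ref{thm transport}-(i) and Cauchy's formula give $\nu\cdot\va(E)\le\int(\theta\cdot\nu)_+\,dS_W\le\P(W)$. Hence $|\va(E)|\le\om_n\rho^n$.

We apply Theorem \ref{thm transport} with $L=\ov B_r$. Then $Q$ has the same volume as the cap $\ov B_r\cap\{x\cdot e\le-t\,r\}$. Let $p$ be the point of $Q$ closest to the origin. If $p\ne0$, convexity gives
\begin{equation}\label{Q in cap}
Q\subset\ov B_r\cap\big\{x:x\cdot p\ge|p|^2\big\}\,.
\end{equation}
Comparing volumes, we find $|p|\le t\,r$ in all cases. By \eqref{transport}, \eqref{one point} and \eqref{disk identity},
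\begin{equation}\label{disk chain}
r\,P(E;\Om)\ge N\,v+\int_{\SS^n}h_Q\,d\w\ge N\,v-|p|\,\om_n\rho^n\ge r\,\Psi_\rho(v)\,.
\end{equation}
So $\psi_W\ge\Psi_\rho$. This applies in particular to $W=D_\rho$, for which a translate of $C_\rho(v)$ gives the opposite inequality.

\noindent{\bf Step two:} We prove (ii). If $E$ is congruent to $C_\rho(v)$ and its base lies in $\pa W$, then $P(E;\Om)\le\Psi_\rho(v)$, and equality follows from (i). Conversely, assume that equality holds throughout \eqref{disk chain}. We claim that $Q$ is a rotation of $\ov B_r\cap\{x\cdot e\le-t\,r\}$.

If $t>0$, then $|p|=t\,r$, and the claim follows from \eqref{Q in cap} by comparing volumes. If $t=0$, then $0\in Q$, so $h_Q\ge0$, and $\int h_Q\,d\w=0$. The measure $\w$ is not zero, since otherwise $\va(E)=0$ and Theorem \ref{thm vector} would give $P(E;\Om)\ge P(B^{(v)})>\Psi_\rho(v)$. Hence $h_Q$ vanishes at some point of $\SS^n$. So $Q$ is contained in a half-ball of the same volume, and the claim follows again.

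We can now apply Theorem \ref{thm transport}-(iii), which gives (ii).

\noindent{\bf Step three:} We prove (iii). The infimum $\psi_W(v)$ is attained for every compact $W$ and every $v>0$; see \cite[Theorem 1.6]{MN}. If $\psi_W(v)=\Psi_\rho(v)$ with $v\ge|B_\rho|/2$, then by (ii) the base of a minimizer is a flat disk of radius $\rho$ contained in $\pa W$. Conversely, such a disk lies in a supporting hyperplane of $W$. Every $C_\rho(v)$ can then be placed on it, so that $\psi_W\le\Psi_\rho$.
\end{proof}

\section{An extremal problem for convex subsets of a ball}\label{section extremal}

In this section $W$, $Z$ and $\s=-\cos\vt$ are as in Theorem \ref{thm curvature}. We set $\bar\a=\pi$ under assumption (a), and $\bar\a=\pi/2$ under assumption (b). In both cases $\pi-\vt\le\bar\a$. The {\bf polar angle} of a non-zero vector is the angle it makes with $e$. Our goal is Proposition \ref{prop extremal}, which bounds $\int(h_Q+\s)_-\,dS_W$ over convex bodies $Q\subset\ov B_1$ of given volume.

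\subsection{Lenses}
Let $\rho(\a)$ and $\zeta(\a)$ be the radius and the height of the parallel of $\pa Z$ along which the normal has polar angle $\a\in(0,\pi)$. Let $R_1(\a)>0$ be the radius of curvature of the meridian there, and let $R_2=\rho/\sin\a$. Then
\begin{equation}\label{meridian}
\rho'=R_1\cos\a\,,\qquad\zeta'=-R_1\sin\a\,,
\end{equation}
and the reciprocal of the Gauss curvature is $F=R_1R_2^{n-1}$. This is also the density of $S_Z$. Since $(\rho^n)'=F\,(\sin^n\a)'$ and $F$ is non-increasing on $(0,\pi/2]$, we have $R_2^n\ge F$ on that interval. By symmetry,
\begin{equation}\label{oblate}
R_1\le R_2\qquad\mbox{on $(0,\pi)$}\,.
\end{equation}

For $0<\a\le\b<\pi$ we define the {\bf lens} $Q(\a,\b)$ as the union of two pieces. The lower piece is $\ov B_1\cap\{x\cdot e\le\cos\b\}$. The upper piece is the set $Z_\a=Z\cap\{x\cdot e\ge\zeta(\a)\}$, scaled by $\lambda=\sin\b/\rho(\a)$ and translated vertically so that the flat faces of the two pieces coincide.

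Along a meridian of $\pa Q(\a,\b)$, the polar angle of the normal runs through $[0,\a]$ and then through $[\b,\pi]$. Hence $Q(\a,\b)$ is a convex body, and
\begin{equation}\label{S of lens}
S_{Q(\a,\b)}=\lambda^n\,S_Z\llcorner A_\a+\H^n\llcorner(\SS^n\setminus A_\b)\,.
\end{equation}
We view its support function as a function of the polar angle $\g$. It equals $\cos(\b-\g)$ for $\g\in[\a,\b]$, and it equals $1$ for $\g\in[\b,\pi]$. Finally, we set
\[
m(\a,\b)=|B_1|-|Q(\a,\b)|\,.
\]

\begin{lemma}\label{lemma lens}
{\bf (i):} If $\a<\b$, then $Q(\a,\b)\subset\ov B_1$, and the upper piece meets $\pa B_1$ only along its rim. The set $B_1\setminus Q(\a,\b)$ is connected. The support function of $Q(\a,\b)$ has positive derivative for $\g\in(0,\a)$.

\noindent{\bf (ii):} We have $\pa_\b m>0$, and $m(\a,\b)\to|B_1|$ as $\b\to\pi$. The function $\a\mapsto m(\a,\a+\vt)$ is strictly increasing on $(0,\pi-\vt)$, and it tends to $|B_1\cap\{x\cdot e>\cos\vt\}|$ as $\a\to0^+$.

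\noindent{\bf (iii):} The polar drop $E_\a$ is a translate of $r\,(B_1\setminus Q(\a,\a+\vt))$, where $r=\rho(\a)/\sin(\a+\vt)$. The volumes of the polar drops cover $(0,\infty)$.
\end{lemma}

\begin{proof}
{\bf Step one:} We prove (i). Let $c(\g)=\zeta(\g)-\rho(\g)\cot\g$. By \eqref{meridian} and \eqref{oblate}, $c'=(R_2-R_1)/\sin\g\ge0$. Hence the number $c_*=\zeta(\a)-\rho(\a)\cot\b$ satisfies $c_*>c(\a)\ge c(\g)$ for $\g\le\a$. In a meridian half-plane, the curved boundary of the upper piece is parametrized by
\[
x(\g)=\lambda\,\big(\rho(\g),\zeta(\g)-c_*\big)\,,\qquad\g\in(0,\a]\,.
\]
If $h$ denotes the support function of the lens, then for $\g\in(0,\a)$
\[
h'(\g)=x(\g)\cdot(\cos\g,-\sin\g)=\lambda\,\sin\g\,\big(c_*-c(\g)\big)>0\,,\qquad\big(|x|^2\big)'=2\,\lambda\,R_1\,h'>0\,.
\]
Since $|x(\a)|=1$, this curve lies in $B_1$ except at its endpoint. It therefore cuts the meridian half-disk into two connected regions, one of which is the meridian section of $B_1\setminus Q(\a,\b)$ and meets the axis. This proves (i).

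\noindent{\bf Step two:} We prove (ii) and (iii). Let $\tau(\a)=N|Z_\a|/(\om_n\rho(\a)^N)$, so that
\[
m(\a,\b)=\om_n\int_0^\b\sin^Ns\,ds-\frac{\om_n}N\,\tau(\a)\,\sin^N\b\,.
\]
If $\a<\pi/2$, then $Z_\a$ is strictly contained in the cone tangent to it along its rim, and so $\tau<\tan\a$. Thus $1-\tau\cot\a>0$ for every $\a\in(0,\pi)$, and $\tau\to0$ as $\a\to0^+$. The derivative of $|Z_\a|$ is $\om_n\rho^nR_1\sin\a$. Hence $\tau'=N\,k\,(1-\tau\cot\a)$, where $k=R_1/R_2\le1$. We find
\begin{align*}
\pa_\b m&=\om_n\sin^N\b\,(1-\tau\cot\b)\,,
\\
(\pa_\a+\pa_\b)\,m&=\om_n\sin^N\b\,\big\{(1-k)(1-\tau\cot\a)+\tau\,(\cot\a-\cot\b)\big\}\,.
\end{align*}
The first expression is positive for $\b\ge\a$, and the second for $\b>\a$. This proves (ii).

The description of $E_\a$ in (iii) follows from the definitions. Its volume $r^Nm(\a,\a+\vt)$ is continuous in $\a$. By (ii), $m(\a,\a+\vt)$ stays between two positive constants. Since $r\to0$ as $\a\to0^+$, and $r\to\infty$ as $\a\to\pi-\vt$, every volume is attained.
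\end{proof}

We now fix $\a_0\in(0,\pi-\vt)$ and set $Q_0=Q(\a_0,\a_0+\vt)$. For a convex body $Q$ and $\a\in[0,\pi]$ we define
\[
\mathcal J(Q,\a)=-\int_{A_\a}(h_Q+\s)\,dS_Z\,.
\]

\begin{lemma}\label{lemma J}
If $Q\subset\ov B_1$ is a convex body with $|Q|\ge|Q_0|$, and $\a\in[0,\bar\a]$, then
\[
\mathcal J(Q,\a)\le\mathcal J(Q_0,\a_0)\,.
\]
Equality holds only if $\a=\a_0$ and $Q=Q_0$.
\end{lemma}

\begin{proof}
{\bf Step one:} For each $\a\in(0,\bar\a)$ we find a lens $Q(\a,\b)$ with volume $|Q_0|$. Let $m_0=m(\a_0,\a_0+\vt)$. We have $m(\a,\a)<m_0$. Under (a) this holds because $m(\a,\a)=0$. Under (b) it holds because $\a<\pi/2\le\vt$, so that $m(\a,\a)<|B_1|/2<m_0$ by Lemma \ref{lemma lens}-(ii).

By the same lemma there is a unique $\b(\a)\in(\a,\pi)$ with $m(\a,\b(\a))=m_0$, and it is continuous in $\a$. The monotonicity of $m(\a,\a+\vt)$ gives
\begin{equation}\label{sign}
\b(\a)-\a>\vt\quad\mbox{if $\a<\a_0$}\,,\qquad\b(\a)-\a<\vt\quad\mbox{if $\a>\a_0$}\,.
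\end{equation}
(The second inequality is trivial when $\a\ge\pi-\vt$.) We set $K_\a=Q(\a,\b(\a))$, so that $K_{\a_0}=Q_0$.

\noindent{\bf Step two:} We maximize in $Q$ for fixed $\a\in(0,\bar\a)$. Since $|Q|\ge|K_\a|$, \eqref{minkowski} gives
\[
\int_{\SS^n}h_Q\,dS_{K_\a}\ge N\,|K_\a|=\int_{\SS^n}h_{K_\a}\,dS_{K_\a}\,.
\]
On $\SS^n\setminus A_{\b(\a)}$ we have $h_Q\le1=h_{K_\a}$. By \eqref{S of lens} it follows that $\int_{A_\a}h_Q\,dS_Z\ge\int_{A_\a}h_{K_\a}\,dS_Z$, that is,
\begin{equation}\label{fixed alpha}
\mathcal J(Q,\a)\le j(\a):=\mathcal J(K_\a,\a)\,.
\end{equation}
If equality holds, then $Q$ is a translate of $K_\a$, and $h_Q=h_{K_\a}$ on the cap $\SS^n\setminus A_{\b(\a)}$. This forces $Q=K_\a$.

\noindent{\bf Step three:} We maximize in $\a$. For $\a_1<\a_2$ in $(0,\bar\a)$, \eqref{fixed alpha} gives
\[
-\int_{A_{\a_2}\setminus A_{\a_1}}(h_{K_{\a_1}}+\s)\,dS_Z\le j(\a_2)-j(\a_1)\le-\int_{A_{\a_2}\setminus A_{\a_1}}(h_{K_{\a_2}}+\s)\,dS_Z\,.
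\]
The function $h_{K_\a}(\theta)$ is continuous in $(\a,\theta)$, and it equals $\cos(\b(\a)-\a)$ on $\pa A_\a$. Hence $j$ is differentiable, with
\[
j'(\a)=\big(\cos\vt-\cos(\b(\a)-\a)\big)\,\frac d{d\a}S_Z(A_\a)\,.
\]
The last factor is positive. By \eqref{sign}, $j$ is strictly increasing on $(0,\a_0]$ and strictly decreasing on $[\a_0,\bar\a)$. This proves the lemma for $\a\in(0,\bar\a)$. At the two endpoints, the strict inequality follows from the continuity of $\mathcal J(Q,\cdot)$ and the strict monotonicity of $j$.
\end{proof}

\subsection{Rearrangement of support functions}
To pass from caps to general sets of normals we use the isoperimetric inequality on $\SS^n$; see \cite[Section 10]{BZ}. A similar use of it, for polar sets in the sphere, is made in \cite{GHS}. We need the following form, where $\dist$ is the geodesic distance.

\begin{lemma}\label{lemma sphere}
Let $X,Y\subset\SS^n$ be non-empty compact sets with $\H^n(X)\ge\H^n(A_b)$ and $\H^n(Y)\ge\H^n(A_\g)$. Then $\dist(X,Y)\le(\pi-b-\g)_+$. If $b,\g>0$ and $\dist(X,Y)=\pi-b-\g>0$, then $X$ and $Y$ are closed caps with antipodal centers and radii $b$ and $\g$.
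\end{lemma}

\begin{proof}
Assume $d=\dist(X,Y)>0$, and let $t\in(0,d)$. The open neighborhoods $I_t(X)$ and $I_{d-t}(Y)$ are disjoint. By spherical isoperimetry, their areas are at least those of caps with radii $b+t$ and $\g+d-t$. Hence $b+\g+d\le\pi$.

In the case of equality, $\H^n(I_t(X))=\H^n(A_{b+t})$ for every $t\in(0,d)$. By the coarea formula, $I_t(X)$ has the same perimeter as $A_{b+t}$ for a.e. such $t$. It is then equivalent to a cap of radius $b+t$, by uniqueness in the isoperimetric problem. So $X$ is contained in the concentric closed cap of radius $b$, and $Y$ is contained in the antipodal closed cap of radius $\g$. Comparing areas, both inclusions are equalities.
\end{proof}

\begin{proposition}\label{prop extremal}
If $Q\subset\ov B_1$ is a convex body with $|Q|=|Q_0|$, then
\begin{equation}\label{extremal}
\int_{\SS^n}(h_Q+\s)_-\,dS_W\le\mathcal J(Q_0,\a_0)\,.
\end{equation}
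If equality holds, then $Q$ is the image of $Q_0$ under a rotation about the origin.
\end{proposition}

\begin{proof}
{\bf Step one:} We symmetrize $Q$. Let $h^*$ be the non-decreasing function of the polar angle that is equimeasurable with $h_Q$ on $\SS^n$. It is continuous, because $h_Q$ is continuous and $\SS^n$ is connected. We define the compact convex set
\[
Q^*=\big\{x\in\ov B_1:x\cdot\theta\le h^*(\theta)\ \ \forall\theta\in\SS^n\big\}\,.
\]
For $s\in(0,1]$ let $X_s=\{\xi\in\SS^n:s\,\xi\in Q\}$. When $X_s\ne\emptyset$, define $b(s)$ by $\H^n(X_s)=\H^n(A_{b(s)})$. Let $\widetilde Q$ be the set of the points $s\,\xi$ with $X_s\ne\emptyset$ and $\dist(\xi,-e)\le b(s)$. This is the spherical symmetral of $Q\setminus\{0\}$. It has volume $|Q|$. It is also closed in $\R^N\setminus\{0\}$, since $Q$ is compact and hence $b$ is upper semicontinuous. We claim that
\begin{equation}\label{inclusion}
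\widetilde Q\subset Q^*\,,\qquad\mbox{so that}\qquad|Q^*|\ge|Q|\,.
\end{equation}

Fix $s$ with $X_s\ne\emptyset$, and fix $\g\in[0,\pi]$. The compact set
\[
Y_\g=\big\{\theta\in\SS^n:h_Q(\theta)\le h^*(\g)\big\}
\]
is non-empty and has area at least $\H^n(A_\g)$. By Lemma \ref{lemma sphere} there are $\xi\in X_s$ and $\theta\in Y_\g$ at distance at most $(\pi-b(s)-\g)_+$. Therefore
\[
h^*(\g)\ge h_Q(\theta)\ge s\,\xi\cdot\theta\ge s\,\cos\big((\pi-b(s)-\g)_+\big)\,.
\]
The right-hand side is the maximum of $x\cdot\theta'$ over $x\in\widetilde Q\cap\pa B_s$ and unit vectors $\theta'$ with polar angle $\g$. This proves \eqref{inclusion}.

\noindent{\bf Step two:} We prove \eqref{extremal}. For every $t\le-\s$ we have
\[
S_W(\{h_Q<t\})\le S_Z(\{h^*<t\})\,.
\]
Under (a) this is immediate. Under (b) we have $t\le0$, so $\{h_Q<t\}$ is the trace on $\SS^n$ of the open convex cone $\{y:h_Q(y)+|t|\,|y|<0\}$, and the assumption applies. In both cases $\{h^*<-\s\}$ is equivalent to a cap $A_\a$ with $\a\in[0,\bar\a]$. We integrate in $t$, and then use $h_{Q^*}\le h^*$, \eqref{inclusion} and Lemma \ref{lemma J}:
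\begin{equation}\label{chain}
\int_{\SS^n}(h_Q+\s)_-\,dS_W\le-\int_{A_\a}(h^*+\s)\,dS_Z\le\mathcal J(Q^*,\a)\le\mathcal J(Q_0,\a_0)\,.
\end{equation}

\noindent{\bf Step three:} We assume equality in \eqref{extremal}, and show that the sets $Y_\g$, $0<\g<\a_0$, are caps. Let $h_0$ be the support function of $Q_0$, viewed as a function of the polar angle. Equality in \eqref{chain} gives $\a=\a_0$, $Q^*=Q_0$, and $h^*=h_0$ on $[0,\a_0]$. The set $\widetilde Q$ is relatively closed and has full measure in $Q_0\setminus\{0\}$, so the two sets coincide.

Let $\g\in(0,\a_0)$. By Lemma \ref{lemma lens}-(i) we have $h_0'(\g)>0$, and we can write
\[
h_0(\g)=s_\g\cos d_\g\,,\qquad h_0'(\g)=s_\g\sin d_\g\,,\qquad s_\g>0\,,\quad d_\g\in(0,\pi)\,.
\]
A point of $\pa Q_0$ whose normal has polar angle $\g$ has norm $s_\g$ and polar angle $\g+d_\g<\pi$. This point belongs to $\widetilde Q$, and so $b(s_\g)\ge\pi-\g-d_\g$. On the other hand, $s_\g\,\xi\cdot\theta\le h_0(\g)$ for all $\xi\in X_{s_\g}$ and $\theta\in Y_\g$, which means that $\dist(X_{s_\g},Y_\g)\ge d_\g$. By Lemma \ref{lemma sphere} there is $e_\g\in\SS^n$ such that
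\begin{equation}\label{caps}
Y_\g=\big\{\theta:\dist(\theta,e_\g)\le\g\big\}\,,\qquad X_{s_\g}=\big\{\xi:\dist(\xi,e_\g)\ge\g+d_\g\big\}\,.
\end{equation}

\noindent{\bf Step four:} We show that $e_\g$ does not depend on $\g$, and conclude. Let $\g$ and $\g+\de$, with $\de>0$ small, lie in a fixed compact subinterval of $(0,\a_0)$. Set $\eta=\dist(e_\g,e_{\g+\de})$. Since $Y_\g\subset Y_{\g+\de}$, we have $\eta\le\de$. By \eqref{caps}, $\dist(X_{s_\g},Y_{\g+\de})=d_\g-\de-\eta$. Therefore
\[
h_0(\g+\de)\ge s_\g\cos(d_\g-\de-\eta)=h_0(\g)\cos(\de+\eta)+h_0'(\g)\sin(\de+\eta)\,.
\]
As $h_0$ is of class $C^2$ on $(0,\a_0)$, Taylor's formula gives $h_0'(\g)\,\eta\le C\,\de^2$. So $\g\mapsto e_\g$ has zero derivative, and is constant.

After rotating $Q$ we can assume $e_\g=e$. Then \eqref{caps} gives $h_Q=h_0$ on $A_{\a_0}$, so that $\mathcal J(Q,\a_0)=\mathcal J(Q_0,\a_0)$. By Lemma \ref{lemma J}, $Q=Q_0$.
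\end{proof}

\section{Comparison theorem under curvature bounds}\label{section curvature}

\begin{proof}[Proof of Theorem \ref{thm curvature}]
Fix $v>0$ and a polar drop $E_{\a_0}$ of volume $v$. Let $Q_0=Q(\a_0,\a_0+\vt)$. By Lemma \ref{lemma lens}-(iii), $E_{\a_0}=z_0+r\,(B_1\setminus Q_0)$ for some $z_0$ and $r>0$.

\noindent{\bf Step one:} We compute the energy of $E_{\a_0}$. The field $x-z_0$ has normal component $r$ on the spherical part of $\pa E_{\a_0}$. On the wetted cap, the outer normal of $E_{\a_0}$ is $-\nu_Z$, and $(x-z_0)\cdot\nu_Z=r\,h_{Q_0}(\nu_Z)$. By the divergence theorem,
\[
N\,v=r\,P(E_{\a_0};\R^N\setminus Z)-r\int_{A_{\a_0}}h_{Q_0}\,dS_Z\,.
\]
The wetted cap has area $S_Z(A_{\a_0})$, and so
\begin{equation}\label{model energy}
\E_{Z,\s}(E_{\a_0})=\frac{N\,v}r-\mathcal J(Q_0,\a_0)\,.
\end{equation}

\noindent{\bf Step two:} We prove \eqref{curvature comparison}. Let $E\subset\Om$ be admissible with $|E|=v$. We apply Theorem \ref{thm transport} with $L=\ov B_r$, and we write the resulting hole as $r\,Q$. Then $Q\subset\ov B_1$ is a convex body with $|Q|=|Q_0|$. By \eqref{transport}, Theorem \ref{thm transport}-(i), Proposition \ref{prop extremal} and \eqref{model energy},
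\begin{equation}\label{final chain}
\E_{W,\s}(E)\ge\frac{N\,v}r+\int_{\SS^n}(h_Q+\s)\,d\w\ge\frac{N\,v}r-\int_{\SS^n}(h_Q+\s)_-\,dS_W\ge\E_{Z,\s}(E_{\a_0})\,.
\end{equation}
Thus $\psi_{W,\s}(v)\ge\E_{Z,\s}(E_{\a_0})$.

It remains to see that $E_{\a_0}$ is a minimizer for $Z$. By what we have just proved, it suffices to check that the assumptions hold for $W=Z$. This is clear for (a). For (b), let $A\subset\SS^n$ be open and convex, so that $A$ and $-A$ are disjoint. The density of $S_Z$ is even, and non-increasing from the poles to the equator. Among sets of a given area, $S_Z$ is therefore largest on the union of two equal polar caps. Hence
\[
2\,S_Z(A)=S_Z\big(A\cup(-A)\big)\le S_Z\big(A^*\cup(-A^*)\big)=2\,S_Z(A^*)\,.
\]
This completes the proof of \eqref{curvature comparison}.

\noindent{\bf Step three:} We characterize equality. If $\E_{W,\s}(E)=\psi_{Z,\s}(v)$, then equality holds throughout \eqref{final chain}. By Proposition \ref{prop extremal}, $Q$ is a rotation of $Q_0$. In particular $B_1\setminus Q$ is connected, by Lemma \ref{lemma lens}-(i). Since \eqref{transport} is also an equality, Theorem \ref{thm transport}-(iii) gives $z\in\R^N$ with
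\[
E=z+r\,(B_1\setminus Q)\,,\qquad z+r\,(B_1\cap\pa Q)\subset\pa W\,.
\]
So $E$ is congruent to $E_{\a_0}$ and its wetted cap lies in $\pa W$. Conversely, an admissible set with these properties has energy at most $\E_{Z,\s}(E_{\a_0})$, and equality follows from \eqref{final chain}.
\end{proof}

\end{document}
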